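\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\Las}{\mathrm{Las}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cL}{\mathcal L}

\title{Integrality Gaps for Dispersers and Bipartite Expanders\\ up to the Kesten--Stigum Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much vertex expansion the Lasserre hierarchy can certify in a random bipartite graph on $[N]\cup[M]$ with constant left degree $D$ and right degree $d$. Our main result is an $\Omega(N)$-level integrality gap that does not require pairwise independence and holds up to the Kesten--Stigum bound. It has the following consequences.
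\begin{enumerate}
\item For dispersers, we determine the Lasserre value for every $d$ and every set density $\rho$ as $M/N\to\infty$. Chen (2015) gave a one-sided bound for infinitely many $d$, with a constant-factor loss in the uncovered fraction.
\item For expanders, small linear-size sets truly expand by $D-1-\epsilon$. When $D=d\ge3$, the Lasserre hierarchy certifies $D/2\pm\epsilon$ at every level from a constant up to $\Omega(N)$. When $d$ is large compared with $D$, it cannot even certify expansion $\epsilon$. This answers a question of Barak and Chen about $(\rho N,D-1.1)$-expanders.
\end{enumerate}
\end{abstract}

\section{Introduction}
Let $G=([N],[M],E)$ be a bipartite graph, and let $\Gamma(S)$ be the set of vertices adjacent to $S$. We write $D$ for the left degree and $d$ for the right degree. Two standard notions ask that $\Gamma(S)$ be large for sets $S\subseteq[N]$.

\begin{definition}
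$G$ is a $(k,s)$-disperser if $|S|=k$ implies $|\Gamma(S)|\ge s$.
\end{definition}
\begin{definition}
$G$ is a $(k,a)$-expander if $|S|=k$ implies $|\Gamma(S)|\ge ak$. It is a $(\le K,a)$-expander if this holds for all $k\le K$.
\end{definition}

Random graphs are excellent in both senses, and the question is whether this can be verified efficiently. Let $\Las_t(G,\rho)$ be the lower bound on $\min_{|S|=\rho N}|\Gamma(S)|$ proved by level $t$ of the Lasserre hierarchy. Chen \cite{Chen} showed that for infinitely many $d$, a random graph has
\[
\Las_{\Omega(N)}(G,\rho)\le\Big(1-C_0\,\frac{1-\rho}{\rho d+1-\rho}\Big)M,\qquad C_0\ge 1/10.
\]
He also obtained gaps for expanders, such as $0.63D$ versus $0.499D$. His solutions are pairwise independent on each right neighborhood. Such solutions expand by $(1-O(\rho d))D$, so they say nothing when $\rho$ is very small, which is where random graphs expand best. Following Barak \cite{Barak}, he asked for the integrality gap of $(\rho N,D-1.1)$-expanders, and noted that his method does not reach expansion $D-\sqrt D$.

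Our main theorem removes the need for pairwise independence. Let $\psi$ be the piecewise linear function on $[0,\infty)$ with $\psi(k)=1/(k+1)$ at the integers. It is convex and decreasing. Constants in $\Omega(\cdot)$ may depend on all fixed parameters.

\begin{theorem}\label{main}
Fix $D,d\ge2$, $\rho\in(0,1)$ and $\epsilon>0$. With high probability, a uniformly random $(D,d)$-biregular graph satisfies
\[
\Las_{\Omega(N)}(G,\rho)\le(\psi(\theta)+\epsilon)\,D\rho N,
\qquad \theta=(d-1)\rho+(1-\rho)\sqrt{\frac{d-1}{D-1}} .
\]
\end{theorem}

Pairwise independence accounts for the term $(d-1)\rho$. The square-root term is new, and it survives as $\rho\to0$.

We first state what the method gives for dispersers. Here we use Chen's model, in which each right vertex independently chooses a uniformly random set of $d$ neighbors.

\begin{theorem}\label{disp}
Fix $d\ge2$, $\rho\in(0,1)$ and $\epsilon>0$, and let $M/N$ be a large enough constant. With high probability:
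\begin{enumerate}
\item $G$ is a $(\rho N,(1-(1-\rho)^d-\epsilon)M)$-disperser.
\item $\Las_t(G,\rho)=\big(\rho d\,\psi((d-1)\rho)\pm\epsilon\big)M$ for every level $t$ from $d$ up to $\Omega(N)$.
\end{enumerate}
\end{theorem}

When $(d-1)\rho$ is an integer, this value is Chen's expression with $C_0=1$. For logarithmic degree, Chen separated sets of size $N^\alpha$ from sets of size $N^{1-\alpha}$. We also record that the second size can be raised to $N/\mathrm{polylog}\,N$.

\begin{theorem}[Informal Statement]\label{logdeg}
For all $\alpha,\delta\in(0,1)$, a random graph with $M=\Theta(N^\alpha)$ and suitable left degree $\Theta(\log N)$ is an $(N^\alpha,(1-\delta)M)$-disperser. However, $N^{\Omega(1)}$ levels cannot rule out a set of $N/(\log N)^{O(1/\alpha)}$ left vertices with at most $\delta M$ neighbors.
\end{theorem}

For expanders we obtain the following answer to the question of Barak and Chen.

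\begin{theorem}\label{exp}
Fix $D,d\ge2$ and $\epsilon>0$. For every small enough constant $\rho>0$, a random $(D,d)$-biregular graph satisfies the following with high probability.
\begin{enumerate}
\item $G$ is a $(\le\rho N,D-1-\epsilon)$-expander.
\item $\Las_{\Omega(N)}(G,\rho)\le\Big(D\,\psi\Big(\sqrt{\tfrac{d-1}{D-1}}\Big)+\epsilon\Big)\rho N$. The factor in front of $\rho N$ is $D/2+\epsilon$ if $d=D$, and at most $2\epsilon$ if $d$ is large in terms of $D$ and $\epsilon$.
\item If $d=D\ge3$, then $\Las_{t_0}(G,\rho)\ge(D/2-\epsilon)\rho N$ for a constant $t_0=t_0(D,\epsilon)$.
\end{enumerate}
\end{theorem}

The constant $D/2$ is Kahale's eigenvalue bound \cite{Kah}. So on random regular bipartite graphs, linearly many levels certify no more small-set expansion than the second eigenvalue does.

The closest earlier result on this barrier is due to Kunisky and Yu \cite{KY}. Assuming a conjecture on detecting random lifts, they show for an infinite sequence of degrees that no efficient certificate beats Kahale's bound. Their unconditional evidence is a lower bound for the local statistics hierarchy, of degree two in the solution variables. Our result concerns only the Lasserre hierarchy, but it is unconditional, covers every degree, and reaches linear level.

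Linear-level lower bounds for random constraint satisfaction begin with Grigoriev, Schoenebeck and Tulsiani \cite{Gri,Sch,Tul}. They were extended to general pairwise uniform predicates by Barak, Chan and Kothari \cite{BCK} and by Kothari, Mori, O'Donnell and Witmer \cite{KMOW}. See \cite{KOS} for global constraints and \cite{CDX} for problems without literals. The gap in Theorem \ref{disp} is within reach of these methods, and Theorem \ref{logdeg} uses nothing else. Theorems \ref{main} and \ref{exp} need correlated neighbors.

For correlated solutions, the earlier bounds we know of have much lower level or need growing degree. Kothari, Potechin and Xu \cite{KPX} treat independent sets in graphs of constant average degree, with a loss polynomial in the level. Jones et al.\ \cite{JPRX} treat densest subgraph at polynomial degree. Chlamt\'a\v c, Dinitz and Makarychev \cite{CDM} give basic SDP and Sherali--Adams gaps for bipartite vertex expansion at logarithmic degree.

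Section 2 gives an overview and the background. Section 3 proves the integrality gaps, and Section 4 proves the matching certificates in Theorems \ref{disp} and \ref{exp}.

\subsection{Discussion}
Our construction is deterministic and applies to every bounded-degree graph of large girth whose small subgraphs are nearly forests. It also gives a linear-level gap for independent sets in random regular graphs (Remark \ref{ind}).

Several questions remain. We do not determine the exact Lasserre value for all triples $(D,d,\rho)$. Our constant in $\Omega(N)$ is extremely small. We prove no NP-hardness, and we do not improve Chen's approximation algorithm.

\section{Preliminaries}
We assume that $\rho N$ is an integer. $B(v,m)$ is the ball of radius $m$ around $v$, and $e(U)$ is the number of edges inside $U$. A graph is \emph{$(s,\eta)$-sparse} if $(1-\eta)e(U)\le|U|$ for every vertex set $U$ with $|U|\le s$.

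\begin{fact}\label{rand}
In the random models of Theorems \ref{main} and \ref{disp}, for all $\eta\in(0,1)$ and $g_0$ there is $\gamma>0$ such that, with high probability, $G$ is $(\gamma N,\eta)$-sparse and has $o(N)$ cycles shorter than $g_0$.
\end{fact}
\begin{proof}
For a constant $C$, any $m\le N/C$ given edges are all present with probability at most $(C/N)^m$. In the biregular case this follows from the configuration model. So the expected number of short cycles is $O(1)$. The expected number of $u$-sets spanning $m=\lfloor u/(1-\eta)\rfloor+1$ edges is at most
\[
\binom{N+M}{u}\binom{u^2}{m}(C/N)^m\le C'^{\,u}(u/N)^{m-u}.
\]
Since $m-u\ge\max(1,\eta u)$, the sum over $u\le\gamma N$ is $o(1)$ for small $\gamma$.
\end{proof}

\subsection{Proof Overview}
On a tree there is a natural random set with few neighbors: a Markov process in which the neighbors of each right vertex have correlation $\lambda$. We want the hierarchy to believe that this process exists on $G$. The difficulty is that its correlations never vanish, whereas the known linear-level constructions need them to vanish across a single constraint.

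We first show that it is enough for correlations to vanish across every path of some constant length $L$. We call such a model \emph{nilpotent}. The local distributions are defined by a closure operation, as in \cite{BCK,KMOW}. Their local Gram--Schmidt proof of positivity is replaced by a continuity argument. We scale the interactions up from zero and show that the moment matrix is never singular along the way. At level one this resembles the relation between the Bethe Hessian and the graph zeta function in \cite{WF}.

We then show that the Markov process can be perturbed into a nilpotent model whenever $\lambda^2(D-1)(d-1)<1$. This is the Kesten--Stigum condition \cite{KS}. Only linear functions carry correlation over long distances. Each vertex orthogonalizes the linear functions in an order given by distance plus a coloring. Adjacent vertices obtain almost the same decomposition, and deleting the small discrepancy makes long-range correlation exactly zero. Comparing bases rooted at adjacent vertices of a tree is an idea that goes back to Julg and Valette \cite{JV}. Finally, we make the correction pointwise small, so that all probabilities stay nonnegative.

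\subsection{Lasserre Hierarchy}
On a finite product space, let $V_t$ be the span of the functions that depend on at most $t$ coordinates. A \emph{level-$t$ pseudo-expectation} is a linear functional $\pE$ on $V_{2t+1}$ with $\pE1=1$ and $\pE p^2\ge0$ for all $p\in V_t$. On any $t$ coordinates it is given by a true distribution. In particular, it respects pointwise inequalities that involve at most $t$ coordinates.

We define $\Las_t(G,\rho)$ as the minimum of $\sum_{j\in[M]}\pE\big[\bigvee_{i\in\Gamma(j)}x_i\big]$ over level-$t$ pseudo-expectations on $\{0,1\}^N$ that satisfy $\pE[(\sum_ix_i-\rho N)p]=0$ for all $p\in V_{2t}$. The program in \cite{Chen} only imposes $\sum_ix_i\ge\rho N$, so our integrality gaps hold for it as well.

\subsection{Tree Process}\label{sec:tree}
Fix $D,d\ge2$ and let $\Delta=\max(D,d)$. Let $\nu$ be a permutation-invariant distribution on $\{0,1\}^d$ whose coordinates have mean $\rho\in(0,1)$ and pairwise correlation $\lambda$. We assume that $\lambda\ge0$ or $d=2$, and that
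\[
\lambda^2(D-1)(d-1)\le\kappa^2\qquad\text{for some }\kappa\in(0,1).
\]
From here to the end of Section \ref{sec:model}, $C$ denotes constants depending only on $D,d,\nu,\kappa$.

Let $Y$ be a finite bipartite tree with left degrees at most $D$ and right degrees at most $d$. The \emph{tree process} assigns a bit $x_y$ to each left vertex $y$. Start with one bit of mean $\rho$ and move outward. At each right vertex, sample the remaining neighbors from the appropriate marginal of $\nu$, conditioned on the bit already known. The law does not depend on the starting vertex and is consistent under restriction to subtrees.

We also allow finitely many independent uniform signs to be stored at each vertex. A function \emph{lives on} a vertex set if it depends only on the bits and signs there. The process has the \emph{Markov property}: given everything on a subtree, the parts of $Y$ attached at different vertices of that subtree are independent.

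Put $\phi_y=(x_y-\rho)/\sqrt{\rho(1-\rho)}$, $\langle f,g\rangle=\E fg$ and $\Sigma_{yy'}=\langle\phi_y,\phi_{y'}\rangle$. Let $\cL_P$ be the span of the $\phi_y$ with $y\in P$, let $\Pi_P$ be the orthogonal projection onto it, and let $\cL=\cL_Y$. For $y,y'\notin P$, put $\Sigma^P_{yy'}=\langle(I-\Pi_P)\phi_y,\phi_{y'}\rangle$.

\begin{lemma}\label{tree}
The tree process has the following properties.
\begin{enumerate}
\item[(a)] $\Sigma_{yy'}=\lambda^{\dist(y,y')/2}$, and $\sum_{y:\dist(i,y)\ge m}\Sigma_{iy}^2\le C\kappa^m$ for every left vertex $i$.
\item[(b)] $\Sigma^{-1}$ has norm at most $C$ and is supported on pairs at distance at most $2$. For every $P$, we have $\Sigma^P\succeq I/C$ and $|\Sigma^P_{yy'}|\le|\Sigma_{yy'}|$.
\item[(c)] Every unit vector $f\in\cL$ satisfies $\Pr[|f|>a]\le2e^{-a^2/C}$.
\item[(d)] A mean-zero function living on a ball $B$ of positive radius splits as $f^{\rm lin}+f^\perp$, with $f^{\rm lin}\in\cL_B$ and $f^\perp\perp\cL$. Two mean-zero functions that are orthogonal to $\cL$ and live on balls at distance at least $3$ are orthogonal.
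\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $y,y'$ share a neighbor, then $\E[\phi_{y'}\mid x_y]=\lambda\phi_y$. At most $C((D-1)(d-1))^k$ vertices lie at distance $2k$ from $i$.

(b) $\Sigma$ is also the covariance of the Gaussian process built in the same way. Its density factorizes over the tree, which gives
\[
\Sigma^{-1}=\sum_{j}\big(\Sigma|_{\Gamma(j)}\big)^{-1}-\sum_y(\deg y-1)e_ye_y^{T},
\]
where $j$ ranges over right vertices and $y$ over left vertices. This proves the first sentence. The matrix $\Sigma^P$ is the inverse of a principal submatrix of $\Sigma^{-1}$, so $\Sigma^P\succeq I/C$.

If $\lambda\ge0$, the off-diagonal entries of $\Sigma^{-1}$ are nonpositive. Hence $\Sigma^{-1}=c(I-Q)$ with $c>0$, $Q$ entrywise nonnegative and $\|Q\|<1$. Comparing Neumann series gives $0\le\Sigma^P_{yy'}\le\Sigma_{yy'}$. If $d=2$ and $\lambda<0$, first change the sign of $\phi_y$ at alternate left vertices.

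(c) Reveal the bits in the order in which they are sampled, one right neighborhood at a time. Each martingale increment of $f$ depends on the bits of one neighborhood, so its supremum is at most $C$ times its $L^2$ norm. The squared norms sum to $1$. Apply Azuma's inequality.

(d) A right vertex of $B$ has either one or all of its neighbors in $B$. Therefore $\E[\phi_y\mid x_B]\in\cL_B$ for every $y$, and $f-\Pi_Bf$ is orthogonal to $\cL$. For the second statement, take a left vertex $y$ strictly between the two balls. The functions are independent given $x_y$. Each has conditional mean zero, because it is orthogonal to $1$ and $\phi_y$.
\end{proof}

\section{Integrality Gaps}
Our main technical result is the following.

\begin{lemma}\label{tech}
Let $D,d,\nu$ be as in Section \ref{sec:tree}, and let $\epsilon>0$. There are $\eta,c>0$ and $g_0$ such that the following holds for all large $s$ and $N$. If $G$ is $(s,\eta)$-sparse and has girth at least $g_0$, left degrees at most $D$ and right degrees at most $d$, then
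\[
\Las_{cs}(G,\rho)\le\Pr_{x\sim\nu}[x\ne0]\,M+\epsilon N.
\]
\end{lemma}

\begin{definition}
A \emph{model} on a graph gives each vertex $v$ a finite state space with a full-support distribution $\pi_v$. It gives each edge $e=uv$ a kernel $K_e(\sigma_u,\sigma_v)\ge-1$ that has mean zero in each argument. We write $\pi=\prod_v\pi_v$ and $K_F=\prod_{e\in F}K_e$. The model is \emph{$L$-nilpotent} if, for every path $F$ with $L$ edges, averaging $K_F$ over the states of the interior vertices gives the zero function.
\end{definition}

\begin{lemma}\label{psd}
Let $L\ge2$, $\eta=1/(12L)$, and let $s$ be large. Suppose that a graph of maximum degree at most $\Delta$ and girth greater than $8L$ is $(s,\eta)$-sparse and carries an $L$-nilpotent model. Then
\[
\pE[f]=\sum_{F\subseteq E,\ |F|\le s/4}\E_\pi[fK_F]
\]
is a pseudo-expectation of level $t=\lfloor\eta s/(64L(\Delta+1))\rfloor$. Under $\pE$, each $\sigma_v$ has law $\pi_v$, two states at distance at least $L$ are independent, and the states at the ends of an edge $e$ have density $1+K_e$ with respect to $\pi$.
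\end{lemma}

\begin{lemma}\label{model}
Let $D,d,\nu$ be as in Section \ref{sec:tree}, and let $\epsilon\in(0,1)$. There is $L$ such that every bipartite graph with these degree bounds and girth at least $10L$ carries an $L$-nilpotent model with the following properties. The state $\sigma_v$ includes a bit $x^v_i$ for each left vertex $i\in B(v,1)$, and under $\pi_v$ these bits follow the tree process. For every edge $ij$, we have $1+K_{ij}\le2\epsilon$ whenever $x^i_i\ne x^j_i$.
\end{lemma}

We prove these two lemmas in Sections \ref{sec:psd} and \ref{sec:model}.

\begin{proof}[Proof of Lemma \ref{tech}]
Apply Lemma \ref{psd} to the model of Lemma \ref{model}. The bits $x_i^i$ have mean $\rho$ and are pairwise independent at distance at least $L$. We correct their sum block by block, in the spirit of \cite{KOS}.

Partition $[N]$ into blocks of size between $n_0$ and $2n_0$. Round $\rho|\beta|$ up or down to an integer $k_\beta$ for each block $\beta$, so that $\sum_\beta k_\beta=\rho N$. Define $x'$ from $(x_i^i)$ by changing as few bits as possible in each block, by a fixed rule, so that block $\beta$ has exactly $k_\beta$ ones. Then $\sum_ix_i'=\rho N$ identically. Each $x_i'$ depends on at most $2n_0$ states, so we obtain a feasible pseudo-expectation of level $\lfloor t/(2n_0)\rfloor$.

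Each block sum has variance at most $2n_0\Delta^L$. So for a large constant $n_0$,
\[
\pE\sum_i|x_i'-x_i^i|\le\frac N{n_0}\Big(1+\sqrt{2n_0\Delta^L}\Big)\le\epsilon N.
\]
For each right vertex $j$ we have the local inequality
\[
\bigvee_{i\in\Gamma(j)}x_i'\le\bigvee_{i\in\Gamma(j)}x_i^j+\sum_{i\in\Gamma(j)}\big(|x_i^j-x_i^i|+|x_i^i-x_i'|\big).
\]
Summing over $j$ bounds the objective by $\Pr_\nu[x\neq0]M+3\epsilon DN$. Now rescale $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $0\le\lambda<((D-1)(d-1))^{-1/2}$. Put $\theta'=(d-1)(\rho+\lambda(1-\rho))$ and $k=\lfloor\theta'\rfloor+1$, so that $k\le d-1$. Let $\nu$ be the permutation-invariant distribution whose number $X$ of ones lies in $\{0,k,k+1\}$, with
\[
k\Pr[X=k]=\rho d\,(k-\theta'),\qquad (k+1)\Pr[X=k+1]=\rho d\,(\theta'-k+1).
\]
Then $\E X=\rho d$ and $\E X(X-1)=\rho d\theta'$, so the mean is $\rho$ and the correlation is $\lambda$. Moreover $\Pr[X>0]=\rho d\,\psi(\theta')$. This is at most $1$, as required, because $\psi$ is convex and decreasing:
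\[
1\ge\Pr[\mathrm{Bin}(d,\rho)>0]=\rho d\,\E\,\psi(\mathrm{Bin}(d-1,\rho))\ge\rho d\,\psi((d-1)\rho)\ge\rho d\,\psi(\theta').
\]

By Fact \ref{rand}, we can delete $o(N)$ edges and apply Lemma \ref{tech} with $s=\gamma N$. Restoring an edge raises the objective by at most $1$. Finally, $dM=DN$, and $\theta'\to\theta$ as $\lambda$ approaches its upper limit.
\end{proof}

\subsection{Nilpotent models give pseudo-expectations}\label{sec:psd}
We prove Lemma \ref{psd}. Call an edge set $F$ \emph{small} if $|F|\le s/4$. Call it \emph{$T$-admissible} if both of the following hold:
\begin{itemize}
\item every vertex of degree $1$ in $F$ lies in $T$;
\item $F$ contains no path of $L$ edges whose interior vertices all lie outside $T$ and have degree $2$ in $F$.
\end{itemize}
If $F$ is not $T$-admissible, then $\E_\pi[K_F\mid\sigma_T]=0$. A union of $T$-admissible sets is $T$-admissible. Indeed, if the union had a forbidden path, any member containing its first edge would contain the whole path.

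Let $E(A)$ be the set of edges inside $A$. Call a vertex set $A$ \emph{closed} if $|V(F)\setminus A|\ge(1-2\eta)|F|$ for every small $F$ disjoint from $E(A)$. The empty set is closed, by sparsity.

Every $S$ with $|S|\le\eta s/2$ lies in a closed set of size at most $|S|/\eta$. To see this, let $A\supseteq S$ maximize $(1-2\eta)e(A)-|A|$ subject to $|A|\le s$. Then $|A|\le|S|+(1-2\eta)e(A)$. Together with sparsity, this gives $e(A)\le|S|/\eta$ and $|A|\le|S|/\eta\le s/2$. Comparing $A$ with $A\cup V(F)$ shows that $A$ is closed.

\begin{claim}\label{count}
Let $A$ be closed. Let $F$ be small, disjoint from $E(A)$, and $(A\cup T)$-admissible. Then $|F|\le4L|T\setminus A|$ and $|V(F)\cap A|\le|T\setminus A|$.
\end{claim}
\begin{proof}
Group the edges of $F$ into pieces connected through vertices outside $A$. The pieces are admissible and share no vertex outside $A$, so it suffices to treat one piece $F$. Suppose it has $n$ vertices outside $A$, of which $b$ lie in $T$.

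Cut $F$ at the vertices of $A\cup T$ and at the vertices of degree at least $3$. This gives $m$ segments. By admissibility and the girth bound, each is a path with fewer than $L$ edges. Let $n'$ be the number of cut vertices outside $A$. Counting degrees gives $2m\ge3n'-2b$. Closedness gives
\[
m-n'=|F|-n\le2\eta|F|\le m/6.
\]
Hence $m\le4b$. It follows that $b\ge1$ and $|F|\le4Lb$.

Let $k$ be the number of edges of $F$ that meet $A$. The vertices outside $A$ are connected, so $|F|\ge n-1+k$. Therefore $k-1\le m/6<b$, and so $k\le b$.
\end{proof}

Take $A=\emptyset$ and $|T|\le s/(32L)$. The claim shows that a union of two small $T$-admissible sets is again small. So there is a largest such set $\cl(T)$, and it has at most $4L|T|$ edges.

For $z\in[0,1]$, define $\pE_z$ in the same way as $\pE$, with $zK_e$ in place of $K_e$. If $f$ depends only on $\sigma_T$, then
\begin{equation}\label{loc}
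\pE_z[f]=\E_\pi\Big[f\prod_{e\in\cl(T)}(1+zK_e)\Big].
\end{equation}
In particular $\pE_z1=1$. If $|T|\le2$, the girth bound makes $\cl(T)$ a forest. It is therefore empty or a path of fewer than $L$ edges joining the two vertices of $T$. This proves the last sentence of Lemma \ref{psd}.

It remains to prove positivity. We use the Efron--Stein decomposition $p=\sum_Tp_T$ with respect to $\pi$. Here $p_T$ depends only on $\sigma_T$ and has mean zero in each of these coordinates.

\begin{claim}\label{nondeg}
For every $z\in[0,1)$, the bilinear form $(p,q)\mapsto\pE_z[pq]$ on $V_t$ is nondegenerate.
\end{claim}
\begin{proof}
Let $0\ne p\in V_t$, and choose $S$ of maximum size with $p_S\ne0$. Let $A$ be a closed set that contains $S$ and all neighbors of $S$, with $|A|\le(\Delta+1)t/\eta$. Put
\[
w_A=\prod_{e\in E(A)}(1+zK_e),\qquad
P_Af=\sum_{F\text{ small},\ F\cap E(A)=\emptyset}z^{|F|}\,\E_\pi[fK_F\mid\sigma_A].
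\]
Let $|T|\le t$. Then $|A\cup T|\le s/(32L)$ and $E(A)\subseteq\cl(A\cup T)$. So \eqref{loc} gives, for every function $g$ of $\sigma_A$,
\begin{equation}\label{cond}
\pE_z[p_T\,g]=\E_\pi[w_A\,g\,P_Ap_T].
\end{equation}

Let $q=P_Ap$. Only $(A\cup T)$-admissible sets $F$ contribute to $P_Ap_T$. The term of such an $F$ depends only on the states in $(T\cap A)\cup(V(F)\cap A)$. By Claim \ref{count}, there are at most $|T|$ of these. Hence $q\in V_t$.

Next we show that $q\ne0$. Every edge at a vertex of $S$ lies in $E(A)$, so no $F$ in the sum touches $S$. If $p_T\neq0$ and $T\ne S$, then some $v\in S$ is missing from $T$, and $P_Ap_T$ does not depend on $\sigma_v$. For $T=S$, only $F=\emptyset$ contributes, so $P_Ap_S=p_S$. Therefore $q_S=p_S\neq0$.

Since $z<1$, we have $w_A>0$ everywhere. Now \eqref{cond} gives $\pE_z[pq]=\E_\pi[w_Aq^2]>0$.
\end{proof}

At $z=0$ the form is the inner product of $L^2(\pi)$, so it is positive definite. Its eigenvalues are continuous in $z$, and by Claim \ref{nondeg} none of them vanishes on $[0,1)$. So the form is positive semidefinite at $z=1$. This proves Lemma \ref{psd}.

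\subsection{Nilpotent models below the Kesten--Stigum bound}\label{sec:model}
We prove Lemma \ref{model}. Fix a large integer $r$, and put $H=(r+5)\Delta^{2r+1}$ and $R=2H+9$. We will take $L=10R$, so the girth is at least $100R$.

All computations take place in the tree process on a ball $Y$ of radius at most $11R$ that contains the vertices involved. We write $\|\cdot\|_1$ for the trace norm, and $f\otimes f'$ for the operator $g\mapsto\langle f',g\rangle f$. When an edge with left endpoint $i$ is fixed, we abbreviate $\Pi_m=\Pi_{B(i,m)}$.

We first cancel the long-range correlation of linear functions.

\begin{lemma}\label{linear}
For each edge $uv$ with left endpoint $i$, there are operators $W_{uv}=W_{vu}^*$ on $\cL_{B(i,H+3)}$, extended by zero on the orthogonal complement and independent of $Y$, with the following properties.
\begin{enumerate}
\item[(a)] $\|W_{uv}\|_1\le C\kappa^{r/2}$, and $\|(I-\Pi_m)W_{uv}\|_1\le CH\kappa^{m/2}$ for all $m\ge1$.
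\item[(b)] Let $v_0,\dots,v_\ell$ be a path with $\ell>2(R+H)$. For all $g\in\cL_{B(v_0,R)}$ and $f\in\cL_{B(v_\ell,R)}$,
\[
\langle g,(I+W_{v_0v_1})\cdots(I+W_{v_{\ell-1}v_\ell})f\rangle=0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By greedy coloring, choose $h:[N]\to\{0,\dots,H\}$ such that $|h(y)-h(y')|\ge r+5$ whenever $0<\dist(y,y')\le2r$.

Seen from a vertex $v$, a left vertex $y$ has \emph{time} $\dist(v,y)+h(y)$. Its \emph{branch} is the neighbor of $v$ in the direction of $y$, or $v$ itself if $y=v$. Group the left vertices of $Y$ into classes by the pair $(\tau,b)$ of time and branch, and order the classes lexicographically. Define $p^v_{\tau,b}=\Pi_{P'}-\Pi_P$, where $P$ is the union of the earlier classes and $P'$ adds the class $(\tau,b)$. For fixed $v$, these projections are mutually orthogonal and sum to the identity on $\cL$.

For an edge $uv$, put $q^{uv}_\tau=\sum_{b\ne v}p^u_{\tau,b}$. Define $W_{uv}$ on $\cL$ by
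\begin{equation}\label{defW}
I+W_{uv}=\sum_{\tau\ge0}\big(q^{uv}_\tau\,p^v_{\tau+1,u}+p^u_{\tau+1,v}\,q^{vu}_\tau\big).
\end{equation}
Clearly $W_{vu}=W_{uv}^*$.

\emph{Proof of (b).} Consider what \eqref{defW} does to a component with label $(\tau,b)$ at $v$. If $b=u$, it produces components with time $\tau-1$ at $u$. If $b\ne u$, it produces a component with label $(\tau+1,v)$ at $u$. A path never steps back. So once the time has increased, it increases at every later step.

The components of $f$ start with time at most $R+H$, and times are nonnegative. After $\ell$ steps, all components therefore have time at least $\ell-(R+H)>R+H$. The components of $g$ have time at most $R+H$, so the inner product is zero.

\emph{Proof of (a).} Let $Z_u$ and $Z_v$ be the sets of left vertices on the two sides of the edge. For a set $Z$, put $w(Z)^2=\sum_{y\in Z}\Sigma_{iy}^2$. Given $P_u\subseteq P_u'\subseteq Z_u$ and $P_v\subseteq P_v'\subseteq Z_v$, consider the second difference
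\[
\Xi=\Pi_{P'_u\cup P'_v}-\Pi_{P_u\cup P'_v}-\Pi_{P'_u\cup P_v}+\Pi_{P_u\cup P_v}.
\]
We claim that $\Xi=0$ if $i\in P_u\cup P_v$, and that in all cases
\begin{equation}\label{xi}
\|\Xi\|_1\le C\,w(P_u'\setminus P_u)\,w(P_v'\setminus P_v),\qquad\|(I-\Pi_m)\Xi\|_1\le C\kappa^{m/2}.
\end{equation}

For $y\in Z_u$ and $y'\in Z_v$ we have $\Sigma_{yy'}=\Sigma_{iy}\Sigma_{iy'}$. So the two sides are orthogonal once $\phi_i$ is projected out. Hence $\Pi_{P\cup\{i\}}$ is a function of $P\cap Z_u$ plus a function of $P\cap Z_v$, and its second difference is zero. Let $\omega_P$ be the unit vector in the direction of $(I-\Pi_P)\phi_i$, or $0$ if $i\in P$. Then $\Pi_P=\Pi_{P\cup\{i\}}-\omega_P\otimes\omega_P$. Thus $\Xi$ is a signed sum of four operators $\omega_P\otimes\omega_P$. It has rank at most $4$, and it vanishes if $i\in P_u\cup P_v$.

By Lemma \ref{tree}(b), the numbers $\gamma_y=\langle\omega_P,\phi_y\rangle$ satisfy $|\gamma_y|\le C|\Sigma_{iy}|$. The coefficient vector of $\omega_P$ in the basis $(\phi_y)$ is $\Sigma^{-1}\gamma$. The entries of $\gamma$ within distance $m-2$ of $i$ contribute a vector in $\cL_{B(i,m)}$. The remaining entries $\gamma_{\rm far}$ contribute a vector of squared norm $\gamma_{\rm far}^T\Sigma^{-1}\gamma_{\rm far}\le C\kappa^m$, by Lemma \ref{tree}(a). This proves the second bound in \eqref{xi}.

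For the first bound, put $P=P_u\cup P_v$. Let $\mathcal S_1$ and $\mathcal S_2$ be the images of $\cL_{P_u'\setminus P_u}$ and $\cL_{P_v'\setminus P_v}$ under $I-\Pi_P$. They intersect trivially, and $\Xi$ is the projection onto $\mathcal S_1+\mathcal S_2$ minus the projections onto $\mathcal S_1$ and $\mathcal S_2$. So its nonzero eigenvalues are plus and minus the cosines of the principal angles between these spaces. By Lemma \ref{tree}(b), unit vectors in these spaces have coefficient vectors of norm at most $C$, and $|\Sigma^P_{yy'}|\le|\Sigma_{iy}\Sigma_{iy'}|$ across the edge. Cauchy--Schwarz bounds the largest cosine by $Cw(P_u'\setminus P_u)w(P_v'\setminus P_v)$. Since the rank is at most $4$, \eqref{xi} follows.

Now put $\delta^{uv}_\tau=q^{uv}_\tau-p^v_{\tau+1,u}$. Since $\sum_\tau(p^v_{\tau+1,u}+q^{vu}_\tau)=I$, equation \eqref{defW} becomes
\begin{equation}\label{Wdelta}
W_{uv}=\sum_\tau\big(\delta_\tau^{uv}\,p^v_{\tau+1,u}-\delta^{vu}_\tau\,q_\tau^{vu}\big).
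\end{equation}
Let $Z_u^\tau$ consist of the vertices of $Z_u$ with time $\tau$ as seen from $u$. Define $Z_v^\tau$ likewise from $v$, and let $Z_u^{\le\tau},Z_v^{\le\tau}$ be the corresponding unions. Each projection $p^u_{\tau,b}$ with $b\ne v$, and also $p^v_{\tau+1,u}$, has the form $\Pi_{P_u'\cup P_v'}-\Pi_{P_u\cup P_v'}$ with
\[
Z_u^{\le\tau-1}\subseteq P_u\subseteq P_u'\subseteq Z_u^{\le\tau},\qquad Z_v^{\le\tau-2}\subseteq P_v'\subseteq Z_v^{\le\tau+1}.
\]
Replacing $P_v'$ by $P_v=Z_v^{\le\tau-2}$ changes such a projection by one operator $\Xi$. After this replacement, the sum $q^{uv}_\tau$ telescopes and equals the replaced $p^v_{\tau+1,u}$. So $\delta^{uv}_\tau$ is a signed sum of at most $\Delta+1$ operators $\Xi$.

All of these vanish when $\tau\ge H+2$, because then $i\in P_u\cup P_v$. The remaining terms of \eqref{Wdelta} involve only projections onto subspaces of $\cL_{B(i,H+3)}$. This shows that $W_{uv}$ is local and independent of $Y$. With \eqref{xi}, it also gives the second bound in (a).

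Finally, \eqref{xi} gives
\[
\|W_{uv}\|_1\le C\sum_{|\tau-\tau'|\le1}w(Z_u^\tau)\,w(Z_v^{\tau'}).
\]
By the choice of $h$, at least one of the two sets in each product is disjoint from $B(i,r)$. Cauchy--Schwarz and Lemma \ref{tree}(a) bound the sum by $C\kappa^{r/2}$.
\end{proof}

The operators $W_{uv}$ are small in trace norm, but their kernels need not be pointwise small. We correct this without changing any inner product that matters.

For each edge $ij$, with $i$ on the left, split $W=W_{ij}$ as $\sum_{m=1}^{H+3}W^{(m)}$. Here $W^{(1)}=\Pi_1W\Pi_1$, and $W^{(m)}=\Pi_mW\Pi_m-\Pi_{m-1}W\Pi_{m-1}$ for $m\ge2$. Lemma \ref{linear}(a), applied to $W$ and $W^*$, gives $\|W^{(m)}\|_1\le C\min(\kappa^{r/2},H\kappa^{m/2})$. Since $H\le C^r$,
\begin{equation}\label{sum}
\sum_mm^2\|W^{(m)}\|_1\le Cr^3\kappa^{r/2}.
\end{equation}

Singular value decompositions of the $W^{(m)}$ give $W_{ij}=\sum_as_a\,\xi_a\otimes\xi_{a'}$. We call each occurrence of a singular vector a \emph{feature}. A feature $\xi_a$ has a \emph{center} $i_a=i$ and a \emph{scale} $m_a=m$, and it is a unit vector in $\cL_{B(i_a,m_a)}$. At most $\Delta^{m+3}$ features have a given center and scale $m$.

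\begin{lemma}\label{clip}
We can store signs at the vertices and find mean-zero functions $\zeta_a\perp\cL$, living on $B(i_a,R-1)$, such that $\|\xi_a+\zeta_a\|_\infty\le Cm_a$ and $\langle\zeta_a,\zeta_b\rangle=0$ for all distinct features $a,b$.
\end{lemma}
\begin{proof}
Clip $\xi_a$ to the interval $[-C_1m_a,C_1m_a]$. By Lemma \ref{tree}(c), for a large constant $C_1$ this changes $\xi_a$ by a function of $L^2$ norm at most $\Delta^{-20m_a}$. Obtain $\zeta_a^0$ from this change by subtracting its mean and its linear part, as in Lemma \ref{tree}(d). The subtracted function is affine in at most $\Delta^{m_a+1}$ bits and has $L^2$ norm at most $\Delta^{-20m_a}$. Since $\Sigma\succeq I/C$, its supremum is at most $C$. Thus
\[
\zeta_a^0\perp\cL,\qquad\|\zeta_a^0\|_2\le\Delta^{-20m_a},\qquad\|\xi_a+\zeta_a^0\|_\infty\le Cm_a.
\]

By Lemma \ref{tree}(d), $c_{ab}=\langle\zeta_a^0,\zeta_b^0\rangle$ is zero unless $\dist(i_a,i_b)\le m_a+m_b+2$. For every pair of distinct features that are this close, store a fresh sign at one of the two centers. Add it to both $\zeta_a^0$ and $\zeta_b^0$, with coefficients of absolute value $\sqrt{|c_{ab}|}$ whose product is $-c_{ab}$. The resulting functions $\zeta_a$ are pairwise orthogonal. They live on $B(i_a,2H+8)$, and the total added to $\zeta_a^0$ has supremum at most
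\[
\sum_{m\ge1}\Delta^{m_a+m+3}\cdot\Delta^{m+3}\cdot\Delta^{-10(m_a+m)}\le1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{model}]
Let $\sigma_v$ be a configuration of bits and signs on $B(v,R)$. Let $\pi_v$ be its law under the tree process, restricted to its support. For an edge $e=ij$, define $K_e^0$ as follows. If $\sigma_i$ and $\sigma_j$ disagree on the intersection of the two balls, then $1+K_e^0=0$. Otherwise $1+K_e^0$ is the reciprocal of the probability of their common restriction.

Put $\tilde\xi_a=\xi_a+\zeta_a$, and define
\[
k_e(\sigma_i,\sigma_j)=\sum_as_a\,\tilde\xi_a(\sigma_i)\,\tilde\xi_{a'}(\sigma_j),\qquad K_e=(1-\epsilon)(K_e^0+k_e),
\]
where the sum is the one for $W_{ij}$. By \eqref{sum} and Lemma \ref{clip}, we have $|k_e|\le\epsilon$ once $r$ is large. So $K_e\ge-1$, and $1+K_e\le2\epsilon$ whenever the two states disagree. Both $K_e^0$ and $k_e$ have mean zero in each argument.

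It remains to prove nilpotency. Let $v_0,\dots,v_L$ be a path with edges $e_1,\dots,e_L$. Let $g$ and $f$ be mean-zero functions of $\sigma_{v_0}$ and $\sigma_{v_L}$. Since the kernels have zero means, it suffices to show that $\E_\pi[gK_{e_1}\cdots K_{e_L}f]=0$.

By the Markov property, gluing consecutive balls with the kernels $1+K_e^0$ reproduces the tree process. So a run of factors $K^0_e$ between two mean-zero functions averages to their inner product. Therefore
\[
\E_\pi[gK_{e_1}\cdots K_{e_L}f]=(1-\epsilon)^L\big\langle g,(I+\widetilde W_1)\cdots(I+\widetilde W_L)f\big\rangle,
\]
where $\widetilde W_k$ is $W_k=W_{v_{k-1}v_k}$ with each $\xi_a$ replaced by $\tilde\xi_a$.

Expand the product. By Lemma \ref{clip}, an inner product of two features from different edges is unchanged when the tildes are dropped. So a function $\zeta_a$ survives only in the first or last inner product of a term. The first has the form
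\[
\langle g,\tilde\xi_a\rangle=\langle g^{\rm lin},\xi_a\rangle+\langle g^\perp,\zeta_a\rangle.
\]
By Lemma \ref{tree}(d), the second summand is zero unless $a$ belongs to one of the first $2R+2$ edges. The same holds at the other end, and $\langle g^\perp,f^\perp\rangle=0$.

Summing the expansion back up, we obtain a linear combination of expressions
\[
\langle g',(I+W_{k+1})\cdots(I+W_{k'})f'\rangle,\qquad k\le2R+2,\quad k'\ge L-2R-2.
\]
Here $g'\in\cL_{B(v_k,R)}$ is $g^{\rm lin}$ or a feature, and $f'\in\cL_{B(v_{k'},R)}$ is $f^{\rm lin}$ or a feature. We have $k'-k\ge6R-4>2(R+H)$. So each expression is zero by Lemma \ref{linear}(b).
\end{proof}

\subsection{Integrality gaps for dispersers}
\begin{proof}[Proof of Theorem \ref{disp}, item 1 and the upper bound in item 2]
A right vertex misses a fixed set of size $\rho N$ with probability at most $(1-\rho)^d$. Hoeffding's inequality and a union bound over $2^N$ sets give item 1.

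The left degrees are binomial with constant mean. So for a large constant $D$, with high probability at most $\epsilon N/2$ edges meet left vertices of degree above $D$. Delete these edges, and one edge from each short cycle. Now apply Lemma \ref{tech} with the distribution $\nu$ from the proof of Theorem \ref{main}, taking $\lambda=0$. The lower bound is proved in Section 4.
\end{proof}

For logarithmic degree we use Chen's formulation, in which the program runs on the graph $G^T$ with the two sides exchanged. It chooses a set of right vertices and minimizes the number of left vertices adjacent to it. The remaining left vertices have all their neighbors outside the chosen set.

\begin{theorem}[Formal version of Theorem \ref{logdeg}]
Fix $\alpha,\delta\in(0,1)$ and a prime $q\ge1/\delta$. Let $n=\lfloor N^\alpha/q\rfloor$, $M=qn$ and $D=\lceil(2/\delta)\ln N\rceil$. Let each left vertex choose $D$ independent uniform neighbors. With high probability, $G$ is an $(\lceil N^\alpha\rceil,(1-\delta)M)$-disperser, and
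\[
\Las_{\Omega(n^{1/4})}(G^T,1-1/q)\le N-N/(\log N)^{O(1/\alpha)}.
\]
\end{theorem}
\begin{proof}
With $K=\lceil N^\alpha\rceil$, the disperser property fails with probability at most $N^K2^M(1-\delta)^{DK}=o(1)$.

For the gap we use the construction of \cite{Gri,Sch,Tul} and the encoding of \cite{Chen}, with a smaller code. Identify $[M]$ with $[n]\times\mathbb F_q$, and take a variable $z_u\in\mathbb F_q$ for each $u\in[n]$. A left vertex $i$ has $D$ slots, each holding a variable and a label. Let $b_i\in\mathbb F_q^D$ be its vector of labels. Discard the $o(N)$ left vertices that repeat a variable.

Put $a=\lceil4/\alpha\rceil$ and $s=\lfloor n^{1/4}\rfloor$. The probability that the slots of some $m\le s$ left vertices contain $am$ repetitions is at most $\sum_{m\le s}(N(eD^2m/n)^a)^m=o(1)$. So we may assume that in every set of $m\le s$ left vertices, at most $2am$ slots share their variable with another slot.

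The Varshamov bound gives a linear code $\mathcal C\subseteq\mathbb F_q^D$ with dual distance above $4a$ and $|\mathcal C|\le q(qD)^{4a}$. Call $v\in\mathbb F_q^n$ \emph{derivable} if $v=\sum_{i\in I}c_i$, where $|I|\le s/4$ and each $c_i$ is a nonzero word of $\mathcal C^\perp$ placed on the variables of $i$. Any sum of this form with $|I|\le s$ has weight at least $|I|$. So derivations are unique.

Let $\omega=e^{2\pi\sqrt{-1}/q}$. Set $\pE[\omega^{\langle v,z\rangle}]=\omega^{\sum_i\langle c_i,b_i\rangle}$ if $v$ is derivable, and $0$ otherwise. On vectors of weight at most $s/16$, having a derivable difference is an equivalence relation, since such a difference needs at most $s/8$ terms. The moment matrix is therefore a direct sum of positive rank-one blocks.

Suppose $v$ is derivable and supported on the variables of $i$. If its derivation used $m\ge1$ other left vertices, these would have more than $4am\ge2a(m+1)$ nonzero slots. One of those slots would be unshared, a contradiction. Hence the variables of $i$ are uniform on $b_i+\mathcal C$ under $\pE$.

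Choose the right vertex $(u,b)$ when $z_u\ne b$. Exactly $(1-1/q)M$ vertices are chosen. Each remaining left vertex avoids all of them with pseudo-probability $1/|\mathcal C|$.
\end{proof}

\subsection{Integrality gaps for expanders}
\begin{proof}[Proof of Theorem \ref{exp}, items 1 and 2]
Apply Fact \ref{rand} with $\eta=\min(\epsilon/D,1/2)$, and let $\rho\le\gamma/(D+1)$. For $|S|\le\rho N$, sparsity of $S\cup\Gamma(S)$ gives $(1-\eta)D|S|\le|S|+|\Gamma(S)|$. This proves item 1. Item 2 follows from Theorem \ref{main}, because $\theta\ge\sqrt{(d-1)/(D-1)}$ and $\psi$ is decreasing.
\end{proof}

\begin{remark}\label{ind}
For a random $D$-regular graph on $n$ vertices, with $D\ge3$, the $\Omega(n)$-level Lasserre value of maximum independent set is at least $\big(1/(1+\sqrt{D-1})-\epsilon\big)n$ with high probability. To see this, subdivide every edge, so that $d=2$, and take $\nu$ with $\nu(1,1)=0$. Then $\lambda=-\rho/(1-\rho)$, which is allowed whenever $\rho<1/(1+\sqrt{D-1})$. Remove the short cycles and apply Lemmas \ref{psd} and \ref{model} with a small error parameter $\epsilon'$. The pseudo-expected number of edges with both endpoints selected is $O(\epsilon'Dn)$. Unselecting those endpoints is a local operation that always produces an independent set.
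\end{remark}

\section{Matching Certificates}
We now prove the two lower bounds on the Lasserre value. In both proofs, $\pE$ is any feasible pseudo-expectation.

\begin{proof}[Proof of Theorem \ref{disp}, lower bound]
Let $X_j=\sum_{i\in\Gamma(j)}x_i$ and $k=\lfloor(d-1)\rho\rfloor+1$. Since $(X_j-k)(X_j-k-1)\ge0$ at integers,
\[
1_{X_j>0}\ge\frac{2X_j}{k+1}-\frac{X_j(X_j-1)}{k(k+1)}.
\]
Write $\sum_jX_j(X_j-1)=x^TAx$, where $A_{ii'}$ is the number of common neighbors of $i\ne i'$ and the diagonal is zero. Fix $\epsilon'>0$ and let $M/N$ be large. Hoeffding's inequality and a union bound over sign vectors give, with high probability,
\[
\|A-\E A\|_{\infty\to1}\le\epsilon'M,\qquad\sum_i|\deg(i)-dM/N|\le\epsilon'M.
\]
By Grothendieck's inequality, $|\pE\,x^T(A-\E A)x|\le2\epsilon'M$. Using the cardinality constraint, we get
\[
\pE\sum_jX_j\ge(\rho d-\epsilon')M,\qquad\pE\sum_jX_j(X_j-1)\le(\rho^2d(d-1)+2\epsilon')M.
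\]
So the objective is at least
\[
\rho d\Big(\frac2{k+1}-\frac{(d-1)\rho}{k(k+1)}\Big)M-2\epsilon'M=\big(\rho d\,\psi((d-1)\rho)-2\epsilon'\big)M.\qedhere
\]
\end{proof}

The last proof is a local version of Kahale's argument. It uses the Bethe Hessian of a subgraph, as in \cite{HMMP}. We need the following theorem of Brito, Dumitriu and Harris \cite{BDH}: with high probability, the second largest adjacency eigenvalue of a random $d$-regular bipartite graph is at most $2\sqrt{d-1}+o(1)$.

\begin{proof}[Proof of Theorem \ref{exp}, item 3]
For $x\in\{0,1\}^N$ with support $S$, let $U$ be the subgraph formed by the edges meeting $S$. Let $A^U_\ell$ count non-backtracking walks of length $\ell$ in $U$, and let $D^U$ be its degree matrix. For $z>0$ and $k\ge2$, put
\[
\mathcal H=I-zA^U_1+z^2(D^U-I),\qquad g=\sum_{\ell<2k}z^\ell A_\ell^U\mathbf 1\ge\mathbf 1.
\]
We have $A_2^U=(A_1^U)^2-D^U$, and $A^U_{\ell+1}=A^U_1A^U_\ell-(D^U-I)A^U_{\ell-1}$ for $\ell\ge2$. For $z<1$ these give, entrywise,
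\[
\mathcal Hg=(1-z^2)\mathbf 1-z^{2k}A^U_{2k}\mathbf 1+z^{2k+1}(D^U-I)A^U_{2k-1}\mathbf 1\ge-z^{2k}A_{2k}^U\mathbf 1.
\]

Let $f=1$ on $S$ and $f=2\sqrt{d-1}/d\le1$ on $\Gamma(S)$. Summing $2f_uf_v\le f_u^2g_v/g_u+f_v^2g_u/g_v$ over the edges of $U$ yields
\[
f^T\mathcal Hf\ge\sum_vf_v^2\frac{(\mathcal Hg)_v}{g_v}\ge-z^{2k}\,\mathbf 1^TA^U_{2k}\mathbf 1\ge-z^{2k}\big(x^TA_{2k}x+d^2x^TA_{2k-2}x\big).
\]
Here $A_\ell$ counts non-backtracking walks in $G$. The last step holds because every left vertex of a walk in $U$ lies in $S$. Each step is a sum of pointwise inequalities in $O_{d,k}(1)$ variables, so it holds under $\pE$ at a constant level.

The matrix $A_\ell$ is a polynomial in the adjacency matrix. On $[-2\sqrt{d-1},2\sqrt{d-1}]$, this polynomial is bounded by $(\ell+1+\frac{\ell-1}{d-1})(d-1)^{\ell/2}$, by its expression in Chebyshev polynomials. The two trivial eigenvalues contribute at most $d^\ell(\sum_ix_i)^2/N$ to $x^TA_\ell x$. So for fixed $\ell\ge2$, \cite{BDH} gives with high probability
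\[
\pE\,x^TA_\ell x\le\big(2\ell(d-1)^{\ell/2}+d^\ell\rho\big)\rho N.
\]
Fix $\epsilon'>0$ and $z<(d-1)^{-1/2}$. Choosing $k$ large and then $\rho$ small, we obtain $\pE f^T\mathcal Hf\ge-\epsilon'\rho N$.

Finally, $f^T\mathcal Hf$ is a linear combination of $|S|$ and $|\Gamma(S)|$ whose coefficients are continuous in $z$. At $z=(d-1)^{-1/2}$ it equals
\[
\frac{4(d-2)}{d^2}\Big(|\Gamma(S)|-\frac d2|S|\Big).
\]
Taking $z$ close to this value and $\epsilon'$ small gives $\pE|\Gamma(S)|\ge(d/2-\epsilon)\rho N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Barak} B. Barak. Sum of squares upper bounds, lower bounds, and open questions. Lecture notes, 2014.
\bibitem{BCK} B. Barak, S. O. Chan, P. Kothari. Sum of squares lower bounds from pairwise independence. STOC 2015.
\bibitem{BDH} G. Brito, I. Dumitriu, K. D. Harris. Spectral gap in random bipartite biregular graphs and applications. arXiv:1804.07808.
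\bibitem{CDX} S. O. Chan, T. d'Orsi, J. Xu. Strongly refuting random CSP without literals. arXiv:2604.27336.
\bibitem{Chen} X. Chen. Integrality gaps and approximation algorithms for dispersers and bipartite expanders. arXiv:1510.05137.
\bibitem{CDM} E. Chlamt\'a\v c, M. Dinitz, Y. Makarychev. Minimizing the union: tight approximations for small set bipartite vertex expansion. SODA 2017.
\bibitem{Gri} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. Theoret. Comput. Sci., 2001.
\bibitem{HMMP} J.-T. Hsieh, T. McKenzie, S. Mohanty, P. Paredes. Explicit two-sided unique-neighbor expanders. STOC 2024.
\bibitem{JPRX} C. Jones, A. Potechin, G. Rajendran, J. Xu. Sum-of-squares lower bounds for densest $k$-subgraph. STOC 2023.
\bibitem{JV} P. Julg, A. Valette. $K$-theoretic amenability for $SL_2(\mathbb Q_p)$, and the action on the associated tree. J. Funct. Anal., 1984.
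\bibitem{Kah} N. Kahale. Eigenvalues and expansion of regular graphs. J. ACM, 1995.
\bibitem{KS} H. Kesten, B. P. Stigum. Additional limit theorems for indecomposable multidimensional Galton--Watson processes. Ann. Math. Statist., 1966.
\bibitem{KMOW} P. Kothari, R. Mori, R. O'Donnell, D. Witmer. Sum of squares lower bounds for refuting any CSP. STOC 2017.
\bibitem{KOS} P. Kothari, R. O'Donnell, T. Schramm. SOS lower bounds with hard constraints: think global, act local. ITCS 2019.
\bibitem{KPX} P. Kothari, A. Potechin, J. Xu. Sum-of-squares lower bounds for independent set on ultra-sparse random graphs. STOC 2024.
\bibitem{KY} D. Kunisky, X. Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. arXiv:2404.17012.
\bibitem{Sch} G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.
\bibitem{Tul} M. Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. STOC 2009.
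\bibitem{WF} Y. Watanabe, K. Fukumizu. Graph zeta function in the Bethe free energy and loopy belief propagation. NIPS 2009.
\end{thebibliography}
\end{document}
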